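# A positive proportion of critical zeros without an Euler product

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive proportion of the zeros of the $L$-function of a self-dual cusp form of half-integral weight, other than a combination of unary theta series, lie on the critical line. We prove the same for the Epstein zeta function of almost every real binary quadratic form. For almost every such form we also show that a positive proportion of the zeros lie off the line. All results are unconditional.

## 1. Introduction

We study Dirichlet series with Hecke's functional equation, normalised so that the critical line is $\Re s=\frac12$. Such a series has $\sim\frac T\pi\log T$ zeros with $0<\Im s\le T$. Let $\mathcal N_0(T)$ count the $t\in(0,T]$ for which $\frac12+it$ is a zero of odd order.

Selberg [Se] proved $\mathcal N_0(T)\gg T\log T$ for the Riemann zeta function, and Hafner [Haf] proved it for Hecke eigenforms of integral weight. Selberg and Rezvyakova extended this to certain finite linear combinations of Euler products (see [Re]). These proofs use mollifiers built from Euler products, and they leave two classical families untouched.

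**Half-integral weight.** Yoshida [Y] found zeros off the critical line numerically. Infinitely many critical zeros were obtained, in various cases, by Meher–Pujahari–Srinivas [MPS1], Meher–Pujahari–Shankhadhar [MPS2] and Kim [K]. The best bound I know is Ribeiro's $\mathcal N_0(T)\gg T$ [Ri], proved by Lekkerkerker's version of the Hardy–Littlewood method.

**Epstein zeta functions.** Hardy's theorem for binary forms goes back to Potter and Titchmarsh [PT]. For *integral* forms, Rezvyakova [Re] obtained a positive proportion, and Bombieri and Hejhal [BH] showed conditionally that almost all zeros are critical. For forms not proportional to an integral form, I know of no lower bound of larger order than $T$.

We obtain the correct order of magnitude in both families.

**Theorem 1.** Let $\kappa\in\{\frac32,\frac52,\dots\}$ and $4\mid N$. Let
$$f(\tau)=\sum_{n\ge1}a(n)n^{(\kappa-1)/2}e(n\tau)\in S_\kappa(\Gamma_1(N))$$
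be nonzero, and put $L(s,f)=\sum a(n)n^{-s}$. If $\kappa=\frac32$, assume that $f$ is not a linear combination of unary theta series. Suppose that $f$ is self-dual, in the sense that for some $q>0$ and $|\omega|=1$ the function $\omega q^{it}\Gamma(\frac\kappa2+it)L(\frac12+it,f)$ is real for real $t$. Then, for large $T$,
$$\mathcal N_0(T)\gg_f T\log T,\qquad \int_T^{2T}|L(\tfrac12+it,f)|\,dt\asymp_f T\sqrt{\log T}.$$

Self-duality holds for Fricke eigenforms with real coefficients, such as Yoshida's example $\theta(\tau)^{-3}\eta(2\tau)^{12}$. It also holds for the additive twists studied in [K, Ri]. The form $f$ need not be a Hecke eigenform.

Now let $Q(m,n)=m^2+\beta mn+\gamma n^2$ be real and positive definite, and put $\zeta(s,Q)=\sum_{v\in\mathbb Z^2\setminus0}Q(v)^{-s}$. Consider the condition

$(D_k)$: there are $c,C>0$ such that $|R(\beta,\gamma)|\ge c\operatorname{ht}(R)^{-C}$ for every nonzero $R\in\mathbb Z[x,y]$ of total degree at most $k$.

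Here $\operatorname{ht}(R)$ is the largest absolute value of a coefficient. Almost every $(\beta,\gamma)$ satisfies every $(D_k)$. Indeed, by the Remez inequality the set $\{|R|\le\varepsilon\}$ has measure $O_k(\varepsilon^{1/k})$ in a fixed box, and the Borel–Cantelli lemma applies. By Liouville's inequality, $(2^{1/7},2^{3/7})$ satisfies $(D_2)$.

**Theorem 2.**

(a) If $(D_2)$ holds, then $\zeta(s,Q)$ has $\mathcal N_0(T)\gg_Q T\log T$ for large $T$.

(b) Suppose that every $(D_k)$ holds, and let $\varepsilon>0$. There is an $A$ such that, whenever $A/\log T\le\eta\le1/A$, the function $\zeta(s,Q)$ has at least
$$\Big(\frac1{4\pi}-\varepsilon\Big)\frac T\eta$$
zeros, counted with multiplicity, in $\Re s>\frac12+\eta$, $\ T-1\le\Im s\le2T+1$.

Taking $\eta=A/\log T$ shows that *for almost every $Q$, the proportion of zeros on the critical line stays bounded away from both $0$ and $1$.* Thus the conclusion of Bombieri and Hejhal fails for generic real forms. We do not prove an analogue of (b) in half-integral weight.

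**Method.** The starting point is the idea, going back to Hardy, that Ribeiro and Yakubovich [RY] develop for the whole Hecke class. The Fourier transform of the completed series on the critical line is its theta series along a ray, and critical zeros are detected by letting the ray approach the boundary. This needs no Euler product. They use the identity near one boundary point. We use it in mean square along the whole ray, as in [T, Ch. X] and [Ri].

The Hardy–Littlewood argument loses a factor $\log T$ for $\zeta(s)$ because its mean square comes from rare large values. We show that our series are as large as their root mean square a positive proportion of the time, so that no mollifier is needed.

To prove this we correlate the series with a short polynomial, as in Rudnick–Soundararajan [RS]. In half-integral weight, the polynomial is built from a sieve and the orthogonality found by Duke and Iwaniec [DI]. We bound it by conditioning on small primes, a device familiar from Harper's work [Har].

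## 2. A criterion

Fix $\kappa\ge1$ and $0<\lambda_1<\lambda_2<\dots\to\infty$. Put
$$L(s)=\sum a_n\lambda_n^{-s},\qquad\Lambda(s)=\Gamma\big(s+\tfrac{\kappa-1}2\big)L(s),\qquad A_j=\sum_{j-1<\lambda_n\le j}|a_n|.$$
We use three hypotheses, in which $C>0$ is a constant.

**(A)** We have $\sum_{j\le X}A_j^2\ll X$ and $\lambda_{n+1}-\lambda_n\gg\lambda_n^{-C}$.

**(B)** $L$ continues holomorphically to a neighbourhood of $\Re s\ge\frac12$, apart from a possible simple pole at $1$, and has polynomial growth there. For some $|\omega|=1$, the function $\omega\Lambda(\frac12+it)$ is real.

**(C)** For every large $X$ there is a set $S\subset\{n:\lambda_n\le X\}$ such that, with $P(t)=\sum_{n\in S}a_n\lambda_n^{-1/2-it}$,
$$\sum_{n\in S}\frac{|a_n|^2}{\lambda_n}\gg\log X,\qquad\int_T^{2T}|P(t)|^4dt\ll T\log^2X\quad(T\ge X^C).$$

**Proposition 3.** Under (A), (B) and (C), for large $T$,
$$\int_T^{2T}|L(\tfrac12+it)|\,dt\asymp T\sqrt{\log T},\qquad \mathcal N_0(T)\gg T\log T.$$

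For $T\ge2$, put $\alpha=\frac\pi2-\frac1T$ and
$$Z(t)=\omega T^{(1-\kappa)/2}e^{\alpha t}\Lambda(\tfrac12+it).$$
This function is real on $\mathbb R$ and decays exponentially. Stirling's formula gives
$$|Z(t-i\eta)|\asymp T^\eta|L(\tfrac12+\eta+it)|\qquad(T\le t\le2T,\ 0\le\eta\le\tfrac14).\tag{1}$$

**Lemma 4.** Assume (A) and (B). Uniformly for $T\ge2$, $0<H\le1$ and $0<\eta\le\frac14$,
$$\int_{\mathbb R}|Z(t)|^2dt\ll T\log T,\qquad\int_{\mathbb R}\Big|\int_t^{t+H}Z(u)\,du\Big|^2dt\ll TH,\tag{2}$$
$$\int_T^{2T}|L(\tfrac12+\eta+it)|^2dt\ll T/\eta.\tag{3}$$

*Proof.* Let $\Theta(w)=\sum a_n\lambda_n^{(\kappa-1)/2}e^{-\lambda_nw}$ and $r=\operatorname{Res}_{s=1}\Lambda(s)$. Mellin inversion and a shift to the critical line give Hardy's identity (compare [RY, Cor. 2.2]):
$$\widehat Z(u):=\int_{\mathbb R} Z(t)e^{-itu}dt=2\pi\omega T^{(1-\kappa)/2}\big(w^{\kappa/2}\Theta(w)-rw^{-1/2}\big),\qquad w=e^{u+i\alpha}.$$
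We claim that
$$\int_U^{U+1}|\widehat Z(u)|^2du\ll T\min(1,Te^{-|U|}).\tag{4}$$
Since $|\widehat Z|$ is even, we may take $U\ge0$. The polar term is then acceptable.

Put $x=e^U$ and $Y=T/x$. Fix a smooth $V\ge0$, supported in $[\frac12,4]$, with $V\ge1$ on $[1,e]$. On expanding $\int V(v)|\Theta(xve^{i\alpha})|^2dv$ we meet the integrals $\int V(v)e^{-v\xi}dv$, where
$$\xi=x\big((\lambda_m+\lambda_n)\sin\tfrac1T+i(\lambda_m-\lambda_n)\cos\tfrac1T\big).$$
Integrating by parts twice, each is
$$\ll e^{-(\lambda_m+\lambda_n)/(4Y)}(1+|\lambda_m-\lambda_n|)^{-2}.$$
Group the $\lambda_n$ into unit intervals and use $2ab\le a^2+b^2$. For some $c>0$ we obtain
$$\int V(v)|\Theta(xve^{i\alpha})|^2dv\ll\sum_jA_j^2j^{\kappa-1}e^{-cj/Y}\ll Y^\kappa\min(1,Y),$$
by (A) and dyadic summation. Multiplying by $T^{1-\kappa}x^\kappa$ proves (4).

The Fourier transforms of $\int_t^{t+H}Z$ and $Z(t-i\eta)$ have moduli at most $\min(H,2/|u|)|\widehat Z(u)|$ and $e^{\eta u}|\widehat Z(u)|$ respectively. Plancherel's theorem and (4) give (2), and also $\int|Z(t-i\eta)|^2dt\ll T^{1+2\eta}/\eta$. By (1), this implies (3). ∎

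*Proof of Proposition 3.* Take $X=T^\theta$, with $\theta>0$ fixed and small enough that $T\ge X^C$ and
$$|\log(\lambda_m/\lambda_n)|\ge T^{-1/4}\qquad(\lambda_n\le X,\ m\ne n).$$
Let
$$W(t)=(\pi T)^{-1/2}\int_{5T/4}^{7T/4}e^{-(t-u)^2/T}du.$$
This function is entire. On $\mathbb R$ it lies in $[0,1]$, and it is exponentially small outside $[T,2T]$. Also $\widehat W(0)=T/2$ and $|\widehat W(\xi)|\le Te^{-T\xi^2/4}$.

For $n\in S$, shift to $\Re s=2$, expand $L$, and shift back term by term. The pole contributes an exponentially small amount, so
$$\int L(\tfrac12+it)\lambda_n^{it}W(t)\,dt=\sum_m\frac{a_m}{\sqrt{\lambda_m}}\widehat W\Big(\log\frac{\lambda_m}{\lambda_n}\Big)+O(T^{-10})=\frac T2\frac{a_n}{\sqrt{\lambda_n}}+O(T^{-10}).$$
In the last step we used $T\xi^2/4\ge\sqrt T/8+2|\xi|$ for $|\xi|\ge T^{-1/4}$. Multiply by $\overline{a_n}\lambda_n^{-1/2}$ and sum over $S$. With $L=L(\frac12+it)$ and integrals over $[T,2T]$, Hölder's inequality gives
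$$T\log T\ll\int|LP|\le\Big(\int|L|\Big)^{1/2}\Big(\int|L|^2\Big)^{1/4}\Big(\int|P|^4\Big)^{1/4}.$$
By (1), (2) and (C), we get $\int|L|\gg T\sqrt{\log T}$. The matching upper bound follows from (2).

Now let $H=A/\log T$, $I(t)=\int_t^{t+H}Z$ and $J(t)=\int_t^{t+H}|Z|$. The lower bound just proved and (2) give
$$\int_{T-1}^{2T}J\gg HT\sqrt{\log T},\qquad\int_{T-1}^{2T}|I|\ll T\sqrt H=A^{-1/2}HT\sqrt{\log T},$$
with constants independent of $A$. Fix $A$ large, and let $E=\{t\in[T-1,2T]:J(t)>|I(t)|\}$. Then $\int_EJ\gg HT\sqrt{\log T}$, while $\int J^2\ll H^2T\log T$ by (2). Hence $|E|\gg T$.

For each $t\in E$, the function $Z$ changes sign in $(t,t+H)$. Each sign change accounts for a set of $t$ of measure at most $H$. Therefore $\mathcal N_0(3T)\ge|E|/H\gg T\log T$. ∎

## 3. Half-integral weight

### 3.1. Rankin–Selberg sums

Write $\tau=x+iy$. For a bounded function $F$ invariant under a finite-index subgroup of $SL_2(\mathbb Z)$, let $\operatorname{Av}F$ be its hyperbolic average over the quotient. This average is unchanged by substitutions from $GL_2^+(\mathbb Q)$. Put
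$$\langle g,g'\rangle=\frac{(4\pi)^\kappa}{\Gamma(\kappa)}\operatorname{Av}(y^\kappa g\overline{g'}),\qquad h_{X_1,X_2}(n)=\frac1{\Gamma(\kappa)}\int_{n/X_2}^{n/X_1}u^{\kappa-1}e^{-u}du.$$
We have $0\le h_{X_1,X_2}\le1$. If $X_2\ge4X_1$, then $h_{X_1,X_2}\gg1$ on $[X_1,X_2]$. Fourier coefficients are always normalised as in Theorem 1.

**Lemma 5.** Let $4\mid M$, and let $g,g'\in S_\kappa(\Gamma_1(M))$ have coefficients $b(n),b'(n)$. Put $B=\sup y^\kappa|gg'|$. For $1\le X_1<X_2$,
$$\sum_n\frac{b(n)\overline{b'(n)}}nh_{X_1,X_2}(n)=\langle g,g'\rangle\log\frac{X_2}{X_1}+O_\kappa(BM^2X_1^{-1/3}).$$

*Proof.* Put $F=y^\kappa g\overline{g'}$ and $\Phi(Y)=\int_Y^\infty\int_0^1F\,y^{-2}dx\,dy$ for $0<Y\le1$. Folding onto the standard fundamental domain $\mathcal F$ gives
$$\Phi(Y)=\sum_\sigma\int_{\mathcal F}F(\sigma\tau)\,n_\sigma(\tau,Y)\frac{dx\,dy}{y^2}.$$
Here $\sigma$ runs over $O(M^2)$ coset representatives, and $n_\sigma$ counts the coprime pairs $(c,d)\equiv(0,1)\sigma\pmod M$ with $|c\tau+d|^2\le y/Y$.

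For $\tau\in\mathcal F$, any translate of $y^{-1/2}(\mathbb Z\tau+\mathbb Z)$ has $\pi r^2+O(1+r\sqrt y)$ points in a disc of radius $r$. Möbius inversion therefore gives $n_\sigma=c_M/Y+O((y/Y)^{2/3})$, where $c_M$ depends only on $M$. Hence
$$\Phi(Y)=Y^{-1}\operatorname{Av}F+O(BM^2Y^{-2/3}),$$
the constant being identified by taking $F=1$. Partial integration gives
$$\int_{Y_1}^{Y_2}\int_0^1F\,dx\frac{dy}y=\operatorname{Av}F\cdot\log\frac{Y_2}{Y_1}+O(BM^2Y_2^{1/3}).$$
Take $Y_1=1/(4\pi X_2)$ and $Y_2=1/(4\pi X_1)$, and apply Parseval's identity. ∎

We use the following standard facts.

**(F1)** The Rankin–Selberg asymptotic $\sum_{n\le x}|b(n)|^2\sim\|g\|^2x$ holds. (It also follows from Lemma 5 and Karamata's theorem.) In particular, $b(n)=o(\sqrt n)$.

**(F2)** Let $g_m$ have coefficients $b(mn)$, so that
$$g_m(\tau)=m^{-(\kappa+1)/2}\sum_{j\bmod m}g\Big(\frac{\tau+j}m\Big).$$
If $4m\mid M$, then $g\mapsto g_m$ maps $S_\kappa(M,\chi)$ into $S_\kappa(M,\chi\chi_m)$, where $\chi_m=(\frac{4m}\cdot)$ [Sh, Prop. 1.5].

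**(F3)** For $g\in S_\kappa(N,\chi)$ and $p\nmid N$, the form $p^{1-\kappa}T_{p^2}g$ has coefficients
$$b(p^2n)+\chi(p)\Big(\frac{(-1)^{\kappa-1/2}n}p\Big)\frac{b(n)}{\sqrt p}+\chi(p)^2b(n/p^2)$$
[Sh, Thm. 1.7]. The operator $T_{p^2}$ is normal. On the orthogonal complement of the unary theta series, its eigenvalues are Hecke eigenvalues of cuspidal newforms of weight $2\kappa-1$ (see [P]). By Deligne's bound, $p^{1-\kappa}T_{p^2}$ has norm at most $2$ on this complement. For $\kappa\ge\frac52$ the complement is the whole space.

Until §3.4, let $f\in S_\kappa(\Gamma_1(N))$ be nonzero and orthogonal to the unary theta series. Put $\rho(m,m')=\langle f_m,f_{m'}\rangle$ and $\rho(m)=\rho(m,m)$. Since $y^{\kappa/2}|f_m|\ll\sqrt m$, Lemma 5 with $M=4Nmm'$ gives
$$\sum_k\frac{a(mk)\overline{a(m'k)}}kh_{X_1,X_2}(k)=\rho(m,m')\log\frac{X_2}{X_1}+O_f\big((mm')^3X_1^{-1/3}\big).\tag{5}$$

**Lemma 6.**

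(a) $\rho(m,m')=0$ if some prime $p\nmid N$ divides $mm'$ to an odd power.

(b) $\rho(dm)=\rho(d)$ if $m$ is squarefree and coprime to $Nd$.

(c) $\rho(p^2)\ll_f1$ for primes $p\nmid N$.

(d) For each prime $p$, we have $\rho(p^\nu)=o(p^\nu)$ as $\nu\to\infty$.

*Proof.* (a) Decompose $f$ by nebentypus. By (F2), each resulting integrand transforms under $\Gamma_0(4Nmm')$ by a character $\chi\overline{\chi'}\chi_m\chi_{m'}$. Its conductor is divisible by $p$, so the average vanishes.

(b) By induction, it suffices to show that $\|g_p\|=\|g\|$ when $g\in S_\kappa(\Gamma_1(M))$ and $p\nmid M$. Put $C(b)=\langle g(\cdot+b/p),g\rangle$. Since
$$p^{-1}\sum_{b\bmod p}g(\tau+b/p)=p^{(\kappa-1)/2}g_p(p\tau),$$
taking norms gives $\|g_p\|^2=\sum_{b\bmod p}C(b)$.

For $p\nmid b$, choose $j>0$ with $M\mid j$ and $b(1+j)\equiv-1\pmod p$. The matrices
$$\sigma=\begin{pmatrix}1&0\\pj&1\end{pmatrix},\qquad\sigma'=\begin{pmatrix}1+bj&(1+b+bj)/p\\pj&1+j\end{pmatrix}$$
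lie in $\Gamma_1(M)$, and $\sigma\tau+b/p=\sigma'(\tau-1/p)$. The theta multiplier of $\sigma$ is $1$. Since $1+j\equiv1\pmod4$, that of $\sigma'$ is
$$\Big(\frac{pj}{1+j}\Big)=\Big(\frac{1+j}p\Big)=\Big(\frac{-b}p\Big).$$
Substituting $\tau\mapsto\sigma\tau$ in the average gives $C(b)=(\frac{-b}p)C(-1)$. The terms with $b\not\equiv0$ therefore cancel, leaving $C(0)=\|g\|^2$.

(c) Let $g$ be a nebentypus component of $f$. By Lemma 5,
$$\|g\|^2=\lim_{X\to\infty}\frac1{\log X}\sum_n\frac{|b(n)|^2}nh_{1,X}(n).$$
Minkowski's inequality and (F3) now give $\|g_{p^2}\|\le(2+p^{-1/2}+p^{-1})\|g\|$.

(d) By (F2), every $f_{p^\nu}$ lies in the finite-dimensional space $S_\kappa(\Gamma_1(4Np))$. Hence $\rho(p^\nu)\ll\max_{n\le n_0}|a(np^\nu)|^2$, with $n_0$ and the implied constant independent of $\nu$. Apply (F1). ∎

Part (a) is the Duke–Iwaniec orthogonality. It fails in integral weight.

### 3.2. A set carrying a positive share of the coefficients

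Using Lemma 6(c) and (d), fix $p_0\ge N$ and then $\nu\ge1$ so that
$$\sum_{p>p_0}\frac{\rho(p^2)}{p^2}\le\frac{\rho(1)}5,\qquad\sum_{p\le p_0}\frac{\rho(p^\nu)}{p^\nu}\le\frac{\rho(1)}5.$$
Put $D=\prod_{p\le p_0}p^\nu$. Let $z$ be large and $K=z^{300}$. Define

- $\mathcal M$: the squarefree $m\le z^5$ all of whose prime factors lie in $(p_0,z]$;
- $\mathcal K$: the integers $k\in[K^{1/2},K^2]$ all of whose prime factors exceed $z$.

**Lemma 7.** For some $d\mid D$,
$$\sum_{m\in\mathcal M}\sum_{k\in\mathcal K}\frac{|a(dmk)|^2}{dmk}\gg\log z.$$

*Proof.* Give $n$ the mass $\varpi(n)=|a(n)|^2h_{K,K^2}(n)/n$. Since $h_{X_1,X_2}(\ell k)=h_{X_1/\ell,X_2/\ell}(k)$, formula (5) gives
$$\sum_{\ell\mid n}\varpi(n)=\frac{\rho(\ell)}\ell\log K+O(z^{-10})\qquad(\ell\le z^2).$$
The total mass is $\rho(1)\log K+o(1)$. By (F1) and the decay of $h_{K,K^2}$, the mass outside $[K,K^2]$ is $O(1)$.

The integers divisible by $p^\nu$ for some $p\le p_0$ carry at most a fraction $\frac15+o(1)$ of the mass. So do those divisible by $p^2$ for some $p\in(p_0,z]$.

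Let $m(n)$ be the product of the primes in $(p_0,z]$ that divide $n$. By Lemma 6(b) and Mertens' estimate,
$$\sum_n\varpi(n)\log m(n)=\rho(1)\log K\,(\log z+O(1)).$$
So the integers with $m(n)>z^5$ also carry at most a fraction $\frac15+o(1)$.

Every remaining $n\in[K,K^2]$ is $dmk$ with $d\mid D$, $m\in\mathcal M$ and $k\in\mathcal K$. These integers carry at least a fraction $\frac25-o(1)$ of the mass. Since $h_{K,K^2}\le1$ and $D$ is fixed, the lemma follows. ∎

### 3.3. A large sieve inequality with no logarithmic loss

**Lemma 8.** For $d\mid D$ and arbitrary complex numbers $c_m$,
$$\sum_{k\in\mathcal K}\frac1k\Big|\sum_{m\in\mathcal M}c_ma(dmk)\Big|^2\ll_f\sum_{m\in\mathcal M}\frac m{\varphi(m)}|c_m|^2.$$

*Proof.* For each $m$, take Selberg's sieve weights $\theta_m(r)$, supported on squarefree $r\le z$ coprime to $mD$. They are real and satisfy $\theta_m(1)=1$, $|\theta_m(r)|\le1$ and
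$$\sum_{r,r'}\frac{\theta_m(r)\theta_m(r')}{[r,r']}=\Big(\sum_{\substack{r\le z\\(r,mD)=1}}\frac{\mu^2(r)}{\varphi(r)}\Big)^{-1}\le\frac{mD}{\varphi(mD)\log z}\tag{6}$$
(see [HR, Ch. 3]). Put $s_m(k)=\sum_{r\mid k}\theta_m(r)$. Then $s_m(k)=1$ for $k\in\mathcal K$, so the sum to be estimated is
$$\ll\sum_{k\ge1}\frac{h_{K^{1/2},K^2}(k)}k\Big|\sum_{m\in\mathcal M}c_ms_m(k)a(dmk)\Big|^2.$$
Expand the square, write $\ell=[r,r']$, and apply (5). Since $dm\ell\ll z^7$, the last expression equals
$$\sum_{m,m'}c_m\overline{c_{m'}}\sum_{r,r'}\theta_m(r)\theta_{m'}(r')\Big(\frac{3\log K}{2\ell}\rho(dm\ell,dm'\ell)+O(z^{42}K^{-1/6})\Big).$$
There are at most $z^2$ pairs $(r,r')$, and $(\sum|c_m|)^2\le z^5\sum|c_m|^2$. The errors therefore total $O(z^{-1}\sum|c_m|^2)$.

If $m\ne m'$, some prime $p>p_0$ divides $d^2\ell^2mm'$ to an odd power, so the main term vanishes by Lemma 6(a). If $m=m'$, then $m\ell$ is squarefree and coprime to $Nd$, so $\rho(dm\ell)=\rho(d)$ by Lemma 6(b). Now use (6) and $\log K=300\log z$. ∎

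### 3.4. Proof of Theorem 1

Apply Proposition 3 with $\lambda_n=n/q$ and $a_n=a(n)$. Hypothesis (A) follows from (F1). Hypothesis (B) follows from Hecke's analytic continuation and self-duality. It remains to verify (C), which does not involve self-duality.

First suppose that $f$ is orthogonal to the unary theta series. Choose $z$ so that $K^3=qX$, take $d$ from Lemma 7, and let
$$S=\{dmk:\ m\in\mathcal M,\ m>1,\ k\in\mathcal K\}\subset[1,K^3].$$
By Lemma 8, the terms with $m=1$ contribute $O(1)$ to the sum in Lemma 7. Hence $\sum_{n\in S}|a(n)|^2/n\gg\log X$.

Let $\psi$ be a random completely multiplicative function, with the $\psi(p)$ independent and uniform on the unit circle. For $T\ge X^2$, the mean value theorem for Dirichlet polynomials, applied to $P^2$, gives
$$\int_T^{2T}|P(t)|^4dt\ll T\,\mathbb E\Big|\sum_{k\in\mathcal K}b_k\psi(k)\Big|^4,\qquad b_k=\frac1{\sqrt k}\sum_{\substack{m\in\mathcal M\\m>1}}\frac{a(dmk)\psi(m)}{\sqrt m}.$$
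The $b_k$ depend only on the $\psi(p)$ with $p\le z$. For *every* value of these variables, Lemma 8 gives
$$\sum_k|b_k|^2\ll\sum_{m\le z^5}\frac1{\varphi(m)}\ll\log z.$$
A product $kk'$ with $k,k'\in\mathcal K$ has at most $1200$ prime factors, and so at most $2^{1200}$ divisors. Averaging first over the $\psi(p)$ with $p>z$, we obtain
$$\sum_n\Big|\sum_{kk'=n}b_kb_{k'}\Big|^2\le2^{1200}\Big(\sum_k|b_k|^2\Big)^2\ll\log^2X.$$
This proves (C) in the present case.

In general, write $f=f^0+f^1$, where $f^1$ is a combination of unary theta series and $f^0\ne0$ is orthogonal to them. Construct $S$ for $f^0$. The coefficients of $f^1$ are supported on integers $tr^2$ with $t\mid N$. They vanish on $S$, because each element of $S$ is exactly divisible by a prime not dividing $N$. So the same set $S$ proves (C) for $f$. ∎

## 4. Proof of Theorem 2(a)

Put $\Delta=4\gamma-\beta^2$ and $\kappa=1$. Let $\lambda_n$ run over the distinct nonzero values of $2\pi Q(v)/\sqrt\Delta$. By $(D_1)$, the equality $Q(v)=Q(v')$ forces $v'=\pm v$, and the spacing condition in (A) holds. Thus $a_n=2$ and $L(s)=(2\pi/\sqrt\Delta)^{-s}\zeta(s,Q)$. Epstein's functional equation gives (B).

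For the rest of (A) we use the following consequence of a theorem of Eskin, Margulis and Mozes [EMM, Thm. 1.3].

> Let $\mathsf q$ be a real quadratic form of signature $(2,2)$. Suppose that, for some $n$, we have $\|\mathsf q-\mathsf q'/k\|>k^{-n}$ for all integral forms $\mathsf q'$ and all real $k\ge2$. Then, for fixed $c>0$, there are $O(R^2)$ vectors $x\in\mathbb Z^4$ with $|x|\le R$ and $0<|\mathsf q(x)|<c$.

Take $\mathsf q(v,v')=Q(v)-Q(v')$. An approximation violating the hypothesis would give integers $0<j_0\ll k$ and $j_1$ with $|j_0\beta-j_1|\ll k^{1-n}$. For large $n$ this contradicts $(D_1)$. The zeros of $\mathsf q$ have $v'=\pm v$, so they also number $O(R^2)$. Taking $R\asymp\sqrt X$ gives $\sum_{j\le X}A_j^2\ll X$.

For (C), let $\mathcal V=\{(m,n):n\ge1,\ \gcd(m,n)=1\}$. Counting primitive lattice points gives
$$\#\{v\in\mathcal V:Q(v)\le x\}\sim c_Qx,\qquad c_Q>0.\tag{7}$$
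For $v=(m,n)\in\mathcal V$ we have $Q(v)=\ell_v(\beta,\gamma)$, where $\ell_v(x,y)=m^2+mnx+n^2y$. The $\ell_v$ and the rational primes are pairwise non-associate irreducibles of $\mathbb Z[x,y]$.

Let $S$ correspond to the $v\in\mathcal V$ with $2\pi Q(v)/\sqrt\Delta\le X$. By (7), $\sum_Sa_n^2/\lambda_n\asymp\log X$. For four such vectors, unique factorisation and $(D_2)$ show that either $\{v_1,v_2\}=\{v_3,v_4\}$ as multisets, or
$$\Big|\log\frac{Q(v_1)Q(v_2)}{Q(v_3)Q(v_4)}\Big|\ge X^{-O(1)}.$$
Expanding the fourth power and integrating gives $\int_T^{2T}|P|^4\ll T\log^2X+X^{O(1)}$. This proves (C), and Proposition 3 applies. ∎

## 5. Proof of Theorem 2(b)

It suffices to work along an arbitrary sequence of pairs $(T,\eta)$ with $\eta\to0$ and $\eta\log T\to\infty$. Choose $t$ uniformly in $[T,2T]$, write $\|\cdot\|_2$ for the corresponding $L^2$ norm, and put
$$F(w)=\tfrac12\sqrt\eta\,\zeta(\tfrac12+\eta w+it,Q)\qquad(\Re w>0).$$
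The pole eventually lies outside any given compact set. By (3), dyadic summation and complex conjugation,
$$\|F(w)\|_2^2\ll_\delta1+|\Im w|\qquad(\delta\le\Re w\le1/(4\eta)).\tag{8}$$

Let $G$ be the Gaussian analytic function on $\Re w>0$ with
$$\mathbb E\,G(w)\overline{G(w')}=\frac{c_Q}{w+\overline{w'}}.$$
This is the half-plane form of the function studied by Peres and Virág [PV]. Let $\xi=\prod_p(1-\psi(p)/p)^{-1}$, with $\psi$ as in §3.4 and independent of $G$. Since $\sum_p\psi(p)/p$ converges almost surely, $\xi\ne0$ almost surely.

**Lemma 9.** $F$ converges in law to $\xi G$, locally uniformly on $\Re w>0$.

*Proof.* **Step 1: truncation.** Fix $w$, and choose $0<\delta\le\frac12$ with $\Re w\ge2\delta$. For fixed $B\ge1$, let $g_B(x)=\max(0,1-e^{x-B})$ and
$$F_B(w)=\tfrac12\sqrt\eta\sum_{v\ne0}Q(v)^{-1/2-\eta w-it}g_B(\eta\log Q(v)).$$
This sum has length $e^{B/\eta}=T^{o(1)}$. By Perron's formula,
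$$F_B(w)=\frac1{2\pi i}\int_{\Re u=1/\eta}F(w+u)\frac{e^{Bu}}{u(u+1)}du.$$
Shift to $\Re u=-\delta$, which the convexity bound permits. The pole at $u=0$ contributes $F(w)$. The pole of $\zeta(s,Q)$ contributes $O(e^{B/(2\eta)}T^{-2})=o(1)$. By (8) and Minkowski's inequality,
$$\|F(w)-F_B(w)\|_2\ll_w e^{-\delta B}+o(1).\tag{9}$$

**Step 2: imprimitive vectors.** For fixed $M$, put
$$\xi_M=\sum_{d\le M}d^{-1-2it},\qquad G_B(w)=\sqrt\eta\sum_{v\in\mathcal V}Q(v)^{-1/2-\eta w-it}g_B(\eta\log Q(v)).$$
Up to sign, each nonzero integer vector is uniquely $dv$ with $d\ge1$ and $v\in\mathcal V\cup\{(1,0)\}$. The polynomial $F_B-\xi_MG_B$ has $T^{o(1)}$ frequencies $\log(d^2Q(v))$, which are separated by $T^{-o(1)}$ because of $(D_1)$. Its mean square is therefore the sum of the squared moduli of its coefficients, up to $o(1)$.

By (7), $\eta\sum_{v\in\mathcal V}Q(v)^{-1-2\eta\Re w}\ll_w1$. So the terms with $d>M$ contribute $O_w(1/M)$. The terms with $d\le M$ and $v\in\mathcal V$ contribute $o(1)$, since $g_B$ is Lipschitz and $d^{-2\eta w}\to1$. The terms with $v=(1,0)$ contribute $O(\eta)$. Thus
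$$\|F_B(w)-\xi_MG_B(w)\|_2\ll_wM^{-1/2}+o(1).\tag{10}$$

**Step 3: moments.** Expand a fixed mixed moment of $\xi_M,G_B(w_1),\dots,G_B(w_r)$ and their conjugates. There are $T^{o(1)}$ terms. By unique factorisation in $\mathbb Z[x,y]$ and the conditions $(D_k)$, each frequency either vanishes formally or has modulus at least $T^{-o(1)}$. The moment therefore changes by $o(1)$ if we replace the $p^{-2it}$ and the $Q(v)^{-it}$, $v\in\mathcal V$, by independent uniform variables on the unit circle.

In this model $G_B$ is independent of $\xi_M$. It is a sum of independent rotation-invariant terms of size $O(\sqrt\eta)$. By (7), its covariance tends to
$$c_Q\int_0^\infty e^{-(w+\overline{w'})x}g_B(x)^2dx.$$
Lindeberg's theorem gives a complex Gaussian limit, and Khintchine's inequality gives convergence of all moments. Since $\xi_M$ is bounded, the joint limit law is determined by its moments. It is therefore also the limit law when $t$ is random.

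**Step 4: conclusion.** Let $B,M\to\infty$. The covariance above tends to that of $G$, and $\sum_{d\le M}\psi(d)/d\to\xi$ in $L^2$. By (9) and (10), the finite-dimensional distributions of $F$ converge to those of $\xi G$. Finally, (8) and subharmonicity bound $\mathbb E\sup|F|^2$ on compact sets. Montel's theorem then gives tightness. ∎

Fix $R>1$, and let $n(F)$ count the zeros of $F$ in the rectangle $1<\Re w<R$, $|\Im w|<\frac12$. By the Edelman–Kostlan formula [HKPV, §2.4], the zeros of $G$ have intensity
$$\frac1{4\pi}\nabla^2\log\mathbb E|G(w)|^2=\frac1{4\pi(\Re w)^2}.$$
By Hurwitz's theorem, $n$ is lower semicontinuous at every function that is not identically zero. Lemma 9, Skorokhod's representation theorem and Fatou's lemma give
$$\liminf\mathbb E\,n(F)\ge\mathbb E\,n(G)=\frac1{4\pi}\Big(1-\frac1R\Big).$$

Every zero of $\zeta(s,Q)$ counted by $n(F)$ lies in the region of Theorem 2(b), and it is counted for a set of $t$ of measure at most $\eta$. That region therefore contains at least $(T/\eta)\,\mathbb E\,n(F)$ zeros. Since $R$ is arbitrary, the theorem follows. ∎
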